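\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\Fp{{\mathbb F}_p}
\def\calP{{\mathcal P}}\def\calW{{\mathcal W}}
\def\bfb{{\mathbf b}}\def\bfalp{{\boldsymbol\alpha}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Uniformity in Vinogradov's mean value theorem]{Strongly diagonal behaviour in Vinogradov's mean value theorem, uniformly in the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L15, 11L07, 11P55}
\keywords{Exponential sums, Vinogradov's mean value theorem}
\begin{abstract}
We show that Vinogradov's integral of degree $k$ satisfies $J_{s,k}(X)\le \exp(k^{2+o(1)})X^s$ for every $X\ge1$ and every $s\le \frac12k(k+1)(1-(\log k)^{-1/5})$. Neither the exponent $s$ of $X$ nor the exponent $2$ of $k$ can be reduced. The same argument gives an explicit bound, free of any factor $X^\eps$, for every $s<\frac12k(k+1)$.
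\end{abstract}
\maketitle

\section{Introduction}
Given natural numbers $s$ and $k$, and a real number $X\ge1$, let $J_{s,k}(X)$ count the solutions of
\[
x_1^j+\ldots+x_s^j=y_1^j+\ldots+y_s^j\quad(1\le j\le k)
\]
in positive integers not exceeding $X$. We write $K=\frac12k(k+1)$ throughout. The strongly diagonal estimate
\begin{equation}\label{1.1}
J_{s,k}(X)\le C(s,k,\eps)X^{s+\eps}
\end{equation}
was obtained by Wooley \cite{Woo14} for $s\le K-\frac13k-8k^{2/3}$ when $k$ is large. It is now known for all $s\le K$, by work of Wooley \cite{Woo16,Woo19} and of Bourgain, Demeter and Guth \cite{BDG}. In many applications, however, $k$ grows with $X$, and then the size of the constant matters as much as the exponent.

The explicit estimates in the literature are of two kinds. When $s$ is of order $k^2$, those of Stechkin \cite{Ste} and Ford \cite[Theorem 3]{For} have constants of size $\exp(O(k^3\log k))$, but near $s=K$ their methods miss the correct exponent of $X$ by a positive multiple of $k^2$. Methods that reach the correct exponent produce far larger constants. Steiner \cite{Stei} made efficient congruencing effective for large $s$, and predicted constants of size $k^{k^{O(k^2/\eps)}}$ for the arguments that prove (\ref{1.1}). Johnsrude and Lin \cite[Theorem 1.5]{JL} have a fully explicit form of the main conjecture, valid once $\log\log X\ge3k(4k\log k+1)$. We obtain the correct exponent together with a constant which, in almost all of the critical interval, is smaller even than the classical ones.

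\begin{theorem}\label{thm1}
There is an absolute constant $C$ with the following property. Let $k\ge3$ and $0<\eps<1$, and define $A$ by
\[
\log\log A=C\eps^{-4}\bigl(\log(2\eps^{-1}\log k)\bigr)^2.
\]
Then for every integer $s$ with $1\le s\le(1-\eps)K$, and every $X\ge1$, one has
\[
J_{s,k}(X)\le A^sX^s.
\]
\end{theorem}

The choice $\eps=1/K$ gives $J_{s,k}(X)\ll_kX^s$ for all $s<K$, which contains \cite[Theorems 1.1 and 1.3]{Woo14}. Our main interest is in the dependence on $k$. If $\eps=(\log k)^{-1/5}$, then $\log\log A=o(\log k)$, and we arrive at the following statement. Here and later, a term $o(1)$ depends on $k$ alone and tends to zero as $k\to\infty$.

\begin{corollary}\label{cor}
Whenever $1\le s\le K(1-(\log k)^{-1/5})$ and $X\ge1$, one has
\[
J_{s,k}(X)\le\exp(k^{2+o(1)})X^s.
\]
\end{corollary}

The diagonal solutions number $(1+O_s(1/X))s!X^s$. The constant in such a bound must therefore be at least $s!$, and $\log s!$ has order $k^2\log k$ at the top of this range. Thus the exponent $2$ in Corollary \ref{cor} is best possible. For the remaining values of $s$ we lose a small power of $X$.

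\begin{theorem}\label{thm3}
When $k$ is large, one has
\[
J_{s,k}(X)\le\exp(k^{2+o(1)})\bigl(X^s+X^{2s-K+\Delta}\bigr)
\]
for all $s\in\mathbb N$ and $X\ge1$, where $\Delta=k^2(\log k)^{-1/5}$.
\end{theorem}

For comparison, \cite[Theorem 3]{For} attains $\Delta=0.001k^2$ with $s$ about $3.2k^2$ and a constant of about $k^{2.33k^3}$. In Theorem \ref{thm9} we use Theorem \ref{thm3} to improve, for large $\lambda$, the exponent in Ford's uniform bound for the sums $\sum(n+\theta)^{-it}$, where $n\asymp t^{1/\lambda}$.

We do not reach the statement one would most like, namely that $J_{s,k}(X)\le(Cs)^sX^s$ for all $s<K$. For fixed $\eps$ our $A$ is larger than any power of $k$, it deteriorates rapidly as $s$ approaches $K$, and Theorem \ref{thm1} does not cover $s=K$.

We indicate what is new in the proof, which is self-contained. Confining variables to a residue class modulo $p^t$ produces congruences to the moduli $p^t,p^{2t},\ldots,p^{kt}$. A direct use of them requires $X$ to be exponentially large in $k$, and the trivial bound for smaller $X$ then costs a constant at least as large as $\exp(ck^3)$. We instead share out the group of polynomial phases dual to these congruences among a tree of residue classes. The total size of the group is conserved, while at each branching all shares but one have their effective degree at least halved. After about $\log k$ halvings the shares can be exploited using only small powers of $p$. This is carried out in \S6.

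Several other ingredients are adapted from earlier work. The nested ranks in \S4 correspond to the grades of multigrade efficient congruencing \cite{Woo14}. Pruning, and the comparison of square functions at successive scales, come from Guth, Maldague and Wang \cite{GMW}, and were used $p$-adically in \cite{GLY}. For $k=2$, estimates without $\eps$-loss below the critical exponent, for arbitrary coefficients, were found by a $p$-adic method in \cite{DFGGL}. Theorem \ref{thm7} is a form of refined decoupling in the sense of \cite{GIOW}. The linearisation in \S5 is in the spirit of \cite{KS}, and the slicing in Lemma \ref{lem81} follows an idea of Pramanik and Seeger \cite{PS}.

\section{The basic infrastructure}
From now on $k\ge3$, and all implicit constants are absolute. Let $\eta$ be a positive number smaller than a suitable absolute constant. Put
\begin{equation}\label{2.1}
M=\lceil(\eta^{-1}\log k)^2\rceil,\quad I=\lceil4\eta^{-4}\log M\rceil,\quad D=M^{9I},\quad\mu=2D/M.
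\end{equation}
Fix a prime $p$ with $e^M<p\le2e^M$, and put $q=p^D$. Then $M^{-1}\le\eta$ and $p^\eta\ge k^{\sqrt M}$, so that
\begin{equation}\label{2.2}
p^\eta\ge16k^2,\quad p^\eta\ge2(\log_2p+2)^4\quad\text{and}\quad q^\eta\ge\log q\ge4D.
\end{equation}
The letter $d$ denotes either $k-1$ or $k$, and $K_d=\frac12d(d+1)$. We write $e(x)=e^{2\pi ix}$, and let $\calP$ be the additive group of polynomials of degree at most $d$ over $\Z[1/p]$.

A \emph{class of level $a$} is a set $\sigma=\xi+p^a\Z$ with $0\le\xi<p^a$. Its \emph{children} are the classes $\xi+p^ac+p^{a+1}\Z$, which we index by $c\in\Fp$. For non-zero $P\in\calP$, the \emph{height} $h_\sigma(P)$ is the least integer $h$ for which $p^hP(\xi+p^ay)\in\Z[y]$, and $\overline P_\sigma\in\Fp[y]$ is the reduction of this polynomial modulo $p$. We set $h_\sigma(0)=-\infty$. When $\Lambda$ is a subgroup of $\calP$, we write
\[
\Lambda^\sigma=\{P\in\Lambda:h_\sigma(P)\le0\}.
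\]
For any $\zeta\in\sigma$, the polynomials $((x-\zeta)/p^a)^i$ $(0\le i\le d)$ form a basis of $\calP^\sigma$. Hence, if $\tau\subset\sigma$ has level $a+t$, then
\begin{equation}\label{2.3}
[\calP^\tau:\calP^\sigma]=p^{K_dt}.
\end{equation}

\begin{lemma}\label{lem21}
Let $\sigma$ have level $a$, and let $\tau$ be a class of level $a+t$ contained in the child of $\sigma$ with index $c$. If $P\ne0$, and $\overline P_\sigma$ vanishes to order exactly $m$ at $c$, then
\[
t\deg\overline P_\tau\le h_\sigma(P)-h_\tau(P)\le tm.
\]
\end{lemma}

\begin{proof}
Take $\zeta\in\tau$ and write $p^{h_\sigma(P)}P(\zeta+p^ay)=\sum u_iy^i$. The $u_i$ are integers, and $p\nmid u_m$. On replacing $y$ by $p^ty$, we see that $h_\sigma(P)-h_\tau(P)$ is the least of the numbers $\operatorname{ord}_pu_i+ti$. This minimum is at most $tm$, and is attained at $i=\deg\overline P_\tau$.
\end{proof}

Let $\Omega$ be a torus with its Haar probability measure, and suppose that $\calP$ acts on $\Omega$ by translations $\omega\mapsto\omega+P$ through some homomorphism $\calP\to\Omega$. Consider bounded measurable functions $F_\sigma$ on $\Omega$, indexed by the $q$ classes of level $D$. We call them an \emph{admissible family of degree $d$} if
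\begin{equation}\label{2.4}
F_\sigma(\omega+P)=e(P(\zeta))F_\sigma(\omega)
\end{equation}
whenever $\zeta\in\sigma$, $h_\sigma(P)\le\mu$ and $h_\sigma(P-P(\zeta))\le0$. This property survives multiplication of each $F_\sigma$ by a bounded measurable function of $|F_\sigma|$. We write $F=\sum_\sigma F_\sigma$.

\section{The conditioning process}
In \S\S3--6 we fix an admissible family with $|F_\sigma|\le1$ for all $\sigma$. Our first task is to split $F$ into pieces that behave uniformly at each level. A \emph{type} consists of numbers $\kappa_j,\lambda_j$ $(0\le j<D)$ such that, with $\lambda_D=1$, both $\kappa_j$ and $\lambda_j/\lambda_{j+1}$ are powers of $2$, and
\[
1\le\kappa_j\le p,\qquad1\le\lambda_j/\lambda_{j+1}\le2\kappa_j.
\]
The number $T$ of types is at most $(\log_2p+2)^{2D}$, so (\ref{2.2}) gives
\begin{equation}\label{3.1}
2^DT^2\le q^\eta.
\end{equation}

Given a type and a point $\omega$, we make the following definitions by downward induction on the level. A class $\sigma$ of level $D$ is \emph{occupied} if $F_\sigma(\omega)\ne0$, and we put $F^*_\sigma=F_\sigma$. A class $\tau$ of level $j<D$ is occupied if the number of its occupied children lies in $[\kappa_j,2\kappa_j)$. Let $S_\tau$ be the sum of the functions $F^*$ attached to its children. We put $F_\tau^*=S_\tau$ if $\tau$ is occupied and $\lambda_j$ is the least of the numbers $2^i\lambda_{j+1}$ $(i\ge0)$ that are at least $|S_\tau|$. Otherwise we put $F_\tau^*=0$. A class $\tau$ is \emph{live} at $\omega$ if $F^*_\tau(\omega)\ne0$.

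Thus $|F^*_\tau|\le\lambda_j$, live classes are occupied, and a live class of level below $D$ has a live child. If the parameters of the levels beyond $j$ are fixed and $S_\tau\ne0$, then exactly one choice of $(\kappa_j,\lambda_j)$ makes $F_\tau^*=S_\tau$. It follows by induction that
\begin{equation}\label{3.2}
F=\sum_{\rm types}F^*_{\Z}.
\end{equation}

We now fix a type, and define $\delta_j$ by
\begin{equation}\label{3.3}
p^{\delta_j}=\frac{\lambda_j^2}{2\kappa_j\lambda_{j+1}^2}\quad(0\le j<D).
\end{equation}
Since this ratio lies between $(2p)^{-1}$ and $2p$, we have $|\delta_j|\le1+\eta\le2$. We call the level $j$ \emph{broad} if $\delta_j\ge\eta$.

\begin{lemma}\label{lem31}
A live class of broad level $j$ has more than $k$ children $\tau$ satisfying $|F_\tau^*|>\lambda_{j+1}/p$.
\end{lemma}

\begin{proof}
By (\ref{2.2}) we have $\lambda_j\ge4k\lambda_{j+1}$, so the sum over all children exceeds $\lambda_j/2$ in modulus. Those with $|F_\tau^*|\le\lambda_{j+1}/p$ contribute at most $\lambda_j/4$ in total, and each of the others contributes at most $\lambda_j/(4k)$.
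\end{proof}

\begin{lemma}\label{lem32}
Let $\sigma$ have level $a$, and suppose that $h_\sigma(P)\le h$, where $0\le h\le\mu$ and $a+h\le D$. Then the same subclasses of $\sigma$ are occupied at $\omega+P$ as at $\omega$. Moreover, if $\tau\subseteq\sigma$ has level at least $a+h$, then
\[
F^*_\tau(\omega+P)=e(P(\zeta))F_\tau^*(\omega)\quad(\zeta\in\tau).
\]
\end{lemma}

\begin{proof}
For such $\tau$ one has $h_\tau(P)\le\mu$ and $h_\tau(P-P(\zeta))\le0$, so that $P$ is constant modulo $1$ on $\tau$. At level $D$ the formula is therefore (\ref{2.4}), and this gives the assertion about occupation. The conditions defining $F_\tau^*$ involve only occupation and $|S_\tau|$, so the general formula follows by downward induction.
\end{proof}

\section{The multigrade step}
By the case $h=0$ of Lemma \ref{lem32}, whether $\sigma$ is live at $\omega+P$ depends only on $P$ modulo $\calP^\sigma$. When $\Lambda$ is a subgroup of $\calP$ on which $h_\sigma$ is bounded above, we may thus define
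\[
N(\sigma,\Lambda)=\max_\omega\operatorname{card}\{P\in\Lambda/\Lambda^\sigma:\text{$\sigma$ is live at $\omega+P$}\}.
\]
Write $\sigma=\xi+p^a\Z$ and $\Lambda(h)=\{P\in\Lambda:h_\sigma(P)\le h\}$. Let $\calW_h\subseteq\Fp[y]$ be the image of $\Lambda(h)$ under $P\mapsto p^hP(\xi+p^ay)\bmod p$, and let $\calW_h'$ be the space of derivatives of its elements. Denote their dimensions by $d_h$ and $d_h'$. Multiplication by $p$ shows that $\calW_{h+1}\subseteq\calW_h$. Also $\Lambda(h)/\Lambda(h-1)\cong\calW_h$, whence
\[
\log_p[\Lambda:\Lambda^\sigma]=\sum_{h\ge1}d_h.
\]
As $p>d$, we have $d_h'=d_h-1$ if $1\in\calW_h$, and $d_h'=d_h$ otherwise.

\begin{lemma}\label{lem41}
Suppose that $a$ is broad, and that $h_\sigma\le H$ on $\Lambda$, where $H$ is an integer with $0\le H\le\mu$ and $a+H\le D$. Then
\[
\log_pN(\sigma,\Lambda)\le5d_1+\sum_{h=1}^H(d_h-d_h'\delta_{a+h-1}).
\]
\end{lemma}

\begin{proof}
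Put $n=d_2'$, and call $(c_1,\ldots,c_n)\in\Fp^n$ \emph{separating} if, for each $h\ge2$, evaluation at the first $d_h'$ coordinates maps $\calW_h'$ isomorphically onto $\Fp^{d_h'}$. Evaluations at any $k+1$ distinct points span the dual of each $\calW'_h$. By extending bases, beginning with the largest $h$, we can therefore draw a separating tuple from any set of more than $k$ points.

Fix a separating tuple, and let $\sigma_1,\ldots,\sigma_n$ be the corresponding children of $\sigma$. For $1\le h\le H$ put
\[
G_{i,h}=\lambda_{a+h}^{-2}\Bigl(\prod_{a<j<a+h}2\kappa_j\Bigr)^{-1}\sum_\tau|F_\tau^*|^2,
\]
the sum being over those $\tau\subseteq\sigma_i$ of level $a+h$ such that every class between $\tau$ and $\sigma_i$, inclusive, is occupied. The product bounds the number of these $\tau$, so $0\le G_{i,h}\le1$. Also $G_{i,1}=\lambda_{a+1}^{-2}|F^*_{\sigma_i}|^2$.

Let $2\le h\le H$, and let $P\in\Lambda(h)$ have image $w\in\calW_h$. Consider $\tau\subseteq\sigma_i$ of level $a+h-1$. Take $\zeta\in\tau$, and let $\tau_v$ be the child of $\tau$ containing $\zeta+p^{a+h-1}v$. Since $2(h-1)\ge h$, Taylor's formula gives
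\[
P(\zeta+p^{a+h-1}v)\equiv P(\zeta)+vw'(c_i)/p\pmod1.
\]
Lemma \ref{lem32} consequently shows that
\[
|F_\tau^*(\omega+P)|^2\le\Bigl|\sum_{v\in\Fp}e(vw'(c_i)/p)F^*_{\tau_v}(\omega)\Bigr|^2,
\]
and that the range of summation in $G_{i,h-1}$ is the same at $\omega+P$ as at $\omega$. For fixed $\omega$, then, $G_{i,h-1}(\omega+P)$ is bounded by a function of $w'(c_i)$ alone. By orthogonality and (\ref{3.3}), the mean of this function over $\Fp$ is $p^{-\delta_{a+h-1}}G_{i,h}(\omega)$.

Write $\mathbb E_h$ for the average over $P\in\Lambda(h)/\Lambda^\sigma$. Under this average the values $w'(c_i)$ $(1\le i\le d_h')$ are independent and uniformly distributed. Hence
\[
\mathbb E_h\prod_{i\le d_h'}G_{i,h-1}(\omega+P)\le p^{-d_h'\delta_{a+h-1}}\prod_{i\le d_{h+1}'}G_{i,h}(\omega),
\]
where we have discarded factors not exceeding $1$. Applying this for $h=2,\ldots,H$ in turn, and noting that $d'_{H+1}=0$, we obtain
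\[
\mathbb E_H\prod_{i\le n}G_{i,1}(\omega+P)\le\prod_{h=2}^Hp^{-d_h'\delta_{a+h-1}}.
\]
If $\sigma$ is live at $\omega+P$, then by Lemma \ref{lem31} the product on the left is at least $p^{-2n}$ for some separating tuple. There are at most $p^n$ tuples, so
\[
\log_pN(\sigma,\Lambda)\le3n+\sum_{h=1}^Hd_h-\sum_{h=2}^Hd_h'\delta_{a+h-1}.
\]
This is trivially true also when $n=0$. Since $3n+d_1'\delta_a\le5d_1$, the lemma follows.
\end{proof}

\section{The choice of scale}
We next find a scale on which the partial sums of the $\delta_j$ are nearly linear. For $0\le i\le I$, divide the levels in $[0,D)$ into consecutive intervals of length $M^{9i}$, and let $\mathcal E_i$ be the mean square of the averages of $\delta_j$ over these intervals. Then $4\ge\mathcal E_0\ge\ldots\ge\mathcal E_I\ge0$, so $\mathcal E_i-\mathcal E_{i+1}\le4/I$ for some $i<I$. With this $i$, put
\[
u=M^{9i},\quad r=M^2u\quad\text{and}\quad\phi=\eta/\log M.
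\]
We call the intervals of length $u$ \emph{blocks}, and those of length $M^9u$ \emph{windows}.

A block is \emph{deficient} if its average is smaller than that of its window by more than $\eta$. The mean square of the difference between these two averages is $\mathcal E_i-\mathcal E_{i+1}$, so the deficient blocks have total length at most $4D/(I\eta^2)$. A block is \emph{regular} if, in every run of consecutive blocks beginning with it, the proportion of deficient blocks is at most $\phi$. Working from left to right, we may cover the irregular blocks by disjoint runs in which this proportion exceeds $\phi$. By (\ref{2.1}), the irregular blocks therefore have total length at most
\begin{equation}\label{5.1}
4D/(I\eta^2\phi)\le\eta D.
\end{equation}

Consider a window whose average $\overline\delta$ is at least $5\eta$, and put $\beta=\overline\delta-5\eta$, so that $0\le\beta\le1$. A level $a$ in this window is a \emph{starting level} if it is broad, lies in a regular block, and $a+3M^8u$ still belongs to the window. Given such a level, put $a_0=a$, and let $a_i$ be the least broad level with $a_i\ge a_{i-1}+Mu$. Continue as long as this yields a level not exceeding $a+r$, and let $a_\ell$ be the last level obtained. Finally, put $t_i=a_i-a_{i-1}$, so that $Mu\le t_i\le r$ and $\ell\le M$.

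\begin{lemma}\label{lem51}
Let $a$ be a starting level. Then $t_1+\ldots+t_\ell\ge r/2$, and the sum of any $m$ of the $t_i$ is at most $2mMu+2\phi r$. Furthermore, when $a\le a'\le a+r$ and $0\le h\le2M^8u$, one has
\begin{equation}\label{5.2}
\sum_{a'\le j<a'+h}\delta_j\ge\beta h-4\phi(a'-a)-16u.
\end{equation}
\end{lemma}

\begin{proof}
All the levels in question lie in one window. By regularity, the deficient blocks meeting $[a,a+y)$ have total length at most $\phi(y+2u)$. For $y=r$ this is at most $2\phi r$. A block of this window containing no broad level is deficient. Hence $t_i$ is at most $(M+2)u$ plus the length of the deficient blocks inside $[a_{i-1},a_i)$, which gives the second assertion. Similarly $a+r-a_\ell\le(M+2)u+2\phi r\le r/2$, which gives the first.

The complete non-deficient blocks in $[a',a'+h)$ have average at least $\overline\delta-\eta$. They omit at most $4u+\phi(a'-a)+\eta h$ levels, at each of which $\delta_j\ge\overline\delta-\eta-4$. This yields (\ref{5.2}).
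\end{proof}

\section{The iterative process}
Lemma \ref{lem41} requires heights at most $\mu$, and $\mu$ may be much smaller than $k$. We now break up a group of large height into pieces to which the lemma does apply.

Let $z$ and $R$ be positive. We say that $\Lambda$ has \emph{shape $(z,R)$ at $\sigma$} in either of the following cases:
\begin{enumerate}
\item[(a)] every non-zero $P\in\Lambda$ satisfies $\deg\overline P_\sigma\le z-h_\sigma(P)/R$;
\item[(b)] there is a point $c^*\in\Fp$ such that, for every non-zero $P\in\Lambda$, the polynomial $\overline P_\sigma$ has degree at most $z$ and vanishes at $c^*$ to order at least $h_\sigma(P)/R$.
\end{enumerate}
In both cases $h_\sigma\le zR$ on $\Lambda$, and $d_h\le z-h/R+1$ for $1\le h\le zR$. If we define the \emph{volume} of the shape to be $V=\frac12z^2R$, then
\begin{equation}\label{6.1}
\log_p[\Lambda:\Lambda^\sigma]\le V+zR.
\end{equation}

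Given $t\ge1$, we put $g_b=1/R+b/t$ for each integer $b\ge0$, and define
\begin{equation}\label{6.2}
z_b=\frac z{1+g_bt},\qquad R_b=t+\frac1{g_b}.
\end{equation}
The essential point is that volume is conserved. Indeed,
\begin{equation}\label{6.3}
\tfrac12z_b^2R_b=\tfrac12z^2\Bigl(\frac1{g_b}-\frac1{g_{b+1}}\Bigr),\quad\text{and so}\quad\sum_{b=0}^\infty\tfrac12z_b^2R_b=V.
\end{equation}

\begin{lemma}\label{lem61}
Let $\Lambda$ have shape $(z,R)$ at a class $\sigma$ of level $a$. Let $\tau_0,\ldots,\tau_{B-1}$ be classes of level $a+t$ lying in distinct children of $\sigma$, none of which has index $c^*$ in case {\rm(b)}. Put $\Lambda_0=\Lambda$ and $\Lambda_{b+1}=\Lambda_b^{\tau_b}$. Then $\Lambda_b$ has shape $(z_b,R_b)$ at $\tau_b$ for $0\le b<B$, and
\[
\log_p[\Lambda_B:\Lambda^\sigma]\le V/(1+BR/t)+zR.
\]
\end{lemma}

\begin{proof}
Let $c_b$ be the index of the child containing $\tau_b$. Take a non-zero $P\in\Lambda_b$, and write $h=h_\sigma(P)$. By Lemma \ref{lem21}, the polynomial $\overline P_\sigma$ vanishes to order at least $h/t$ at each of $c_0,\ldots,c_{b-1}$. When $b<B$, it also vanishes to order at least $\deg\overline P_{\tau_b}$ at $c_b$. Counting zeros, we find in either case that $\deg\overline P_{\tau_b}+g_bh\le z$. The same lemma gives $h\ge h_{\tau_b}(P)+t\deg\overline P_{\tau_b}$, and hence
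\[
(1+g_bt)\deg\overline P_{\tau_b}+g_bh_{\tau_b}(P)\le z.
\]
This is condition (a) for the shape $(z_b,R_b)$.

When $b=B$, the prescribed zeros show that the space $\calW_h$ attached to $\Lambda_B$ at $\sigma$ is zero for $h>z/g_B$, and otherwise has dimension at most $z-g_Bh+1$. The sum of these dimensions over $h\ge1$ is at most $z^2/(2g_B)+z/g_B$, and the final claim follows.
\end{proof}

\begin{lemma}\label{lem62}
Let $a$ be a starting level, and let $\tau\subset\sigma$ be classes of levels $a+t_1$ and $a$. Then
\[
\log_pN(\sigma,\calP^\tau)\le(1-\beta+O(\eta))K_dt_1.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem21}, the group $\calP^\tau$ has shape $(d,t_1)$ at $\sigma$, in the sense of (b). Suppose first that $d\le M^6$. Then $dt_1\le M^8u\le\mu$, and Lemma \ref{lem41} applies directly. For $h\ge1$ the elements of $\calW_h$ vanish at $c^*$, so $d_h'=d_h\le d$. The $d_h$ are non-increasing, and have sum $K_dt_1$ by (\ref{2.3}). Partial summation and (\ref{5.2}), with $a'=a$, now give
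\[
\log_pN(\sigma,\calP^\tau)\le(1-\beta)K_dt_1+(16u+5)d.
\]
This suffices because $t_1\ge Mu$. We assume henceforth that $d>M^6$.

To each word $\bfb=(b_1,\ldots,b_i)$ of non-negative integers, with $0\le i\le\ell$, we attach a shape $(z_\bfb,R_\bfb)$. The empty word has shape $(d,t_1)$, and appending a $j$th letter $b$ transforms the shape by (\ref{6.2}) with $t=t_j$. Since $t\le R_b\le R+t$ in (\ref{6.2}), we always have
\[
z_\bfb\le k\quad\text{and}\quad r/M\le R_\bfb\le2r.
\]
Let $V_\bfb$ be the volume of this shape. Let $\nu_\bfb$ be the supremum of $\log_pN(\sigma',\Lambda)$ over classes $\sigma'$ of level $a_i$ and groups $\Lambda$ having this shape at $\sigma'$. Call $\bfb$ \emph{small} if $z_\bfb\le M^6$, and \emph{large} otherwise.

If $\bfb$ is small, the heights are at most $2M^6r=2M^8u\le\mu$, and $d_1\le M^6+1$. We apply Lemma \ref{lem41}, replace $d_h'$ by $d_h$ at a cost of $O(M^6r)$, and use (\ref{5.2}) and (\ref{6.1}) with partial summation. The outcome is
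\begin{equation}\label{6.4}
\nu_\bfb\le(1-\beta)V_\bfb+O(M^6r).
\end{equation}

If $\bfb$ is large, then
\begin{equation}\label{6.5}
V_\bfb\ge\tfrac12M^{11}r,\qquad z_\bfb R_\bfb\le2M^{-6}V_\bfb,\qquad\nu_\bfb\le2V_\bfb,
\end{equation}
the last bound being a consequence of (\ref{6.1}). Suppose in addition that $i<\ell$, and put $B=M^3$, so that $B<k$. By Lemma \ref{lem31}, whenever $\sigma'$ is live there are live classes $\tau_0,\ldots,\tau_{B-1}$ of level $a_{i+1}$ satisfying the hypotheses of Lemma \ref{lem61}. There are at most $p^{Br}$ possible tuples. For a fixed tuple, we count the $P$ for which all these classes are live at $\omega+P$ by choosing $P$ successively modulo $\Lambda_1,\ldots,\Lambda_B$ and $\Lambda^{\sigma'}$. The count is at most
\[
[\Lambda_B:\Lambda^{\sigma'}]\prod_{b<B}N(\tau_b,\Lambda_b).
\]
Since $BR_\bfb/t_{i+1}\ge M^2$, Lemma \ref{lem61} and (\ref{6.5}) show that
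\begin{equation}\label{6.6}
\nu_\bfb\le\sum_{b<B}\nu_{(\bfb,b)}+O(M^{-2}V_\bfb).
\end{equation}

Beginning with the empty word, we apply (\ref{6.6}) until we meet a word that is small or has length $\ell$. To a small word we apply (\ref{6.4}), and to a large word of length $\ell$ we apply (\ref{6.5}). The errors from the small words $(\bfb,b)$ with a given parent $\bfb$ total $O(M^9r)$, which is $O(M^{-2}V_\bfb)$. By (\ref{6.3}), the words of any one length have total volume $V_\emptyset$, and the words at which we stop have total volume at most $V_\emptyset$. As $\ell\le M$, we conclude that
\begin{equation}\label{6.7}
\nu_\emptyset\le(1-\beta+O(M^{-1})+2\varpi)V_\emptyset,
\end{equation}
where $\varpi V_\emptyset$ is the total volume of the large words of length $\ell$. Since $V_\emptyset\le K_dt_1$, it remains to show that $\varpi\ll\eta$.

Choose a word $\bfb$ of length $\ell$ at random, with probability $V_\bfb/V_\emptyset$. Suppose that its first $j-1$ letters produce the shape $(z,R)$. By (\ref{6.2}) and (\ref{6.3}), the next letter is zero with probability $R/(R+t_j)$, and then $R$ becomes $R+t_j$ and $z$ does not increase. A non-zero letter at least halves $z$, and makes the new $R$ at most $2t_j$. A large word therefore has at most $m=\lfloor\log_2k\rfloor$ non-zero letters.

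Put $x_0=t_1$, and let $y_0$ be the sum of the $t_j$ over the initial run of zeros. For $n\ge1$, let $x_n$ be the value of $t_j$ at the $n$th non-zero letter, and let $y_n$ be the sum of the $t_j$ over the run of zeros following it. If there is no such letter, put $x_n=y_n=0$. Condition on the letters preceding the $n$th run. Its initial value of $R$ satisfies $r/M\le R\le2x_n$. The probabilities of successive zeros telescope, so $y_n\ge y$ with probability at most $R/(R+y)$. The conditional expectation of $y_n$ is thus at most
\[
\int_0^r\frac{R}{R+y}\,{\rm d}y=R\log(1+r/R)\le2x_n\log(1+M).
\]
Lemma \ref{lem51} shows that $x_0+\ldots+x_m\ll(m/M+\phi)r$ for every word. It also shows that $\sum_{n\le m}(x_n+y_n)\ge r/2$ for every large word. By Markov's inequality and (\ref{2.1}),
\[
\varpi\ll(m/M+\phi)\log M\ll\eta.
\]
In view of (\ref{6.7}), the proof is complete.
\end{proof}

\section{Large values}
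We now apply Lemma \ref{lem62} repeatedly along a single chain of classes.

\begin{theorem}\label{thm7}
Let $(F_\sigma)$ be an admissible family of degree $d$ with $|F_\sigma|\le1$, and let $U>0$ and $n\ge1$. The set on which $|F|\ge U$, and at most $n$ of the $F_\sigma$ are non-zero, has measure at most
\[
q^{O(\eta K)}U^{-1}(n/U^2)^{K_d}\sum_\sigma\mes\{F_\sigma\ne0\}.
\]
\end{theorem}

\begin{proof}
Fix a type and a class $\sigma$ of level $D$. Let $\sigma_j$ be the class of level $j$ containing $\sigma$, and let $E_j(\sigma)$ be the set on which $\sigma_j,\ldots,\sigma_D$ are all live. This set is invariant under $\calP^{\sigma_j}$. If $a$ is a starting level, we average over $\calP^{\sigma_{a+t_1}}/\calP^{\sigma_a}$ and deduce from (\ref{2.3}) and Lemma \ref{lem62} that
\[
\mes E_a(\sigma)\le p^{-(\beta-O(\eta))K_dt_1}\mes E_{a+t_1}(\sigma).
\]

In each window with $\overline\delta\ge5\eta$, select disjoint intervals $[a,a+t_1)$ from left to right, always taking the first available starting level. There are at most $M^8$ of them. Outside the last $3M^8u$ levels of the window, no gap between them contains a complete regular block, since such a block contains a broad level. So the levels left uncovered comprise irregular blocks and $O(M^8u)$ further levels per window. By (\ref{5.1}), the sum of $\beta t_1$ over all selected intervals is at least $\sum_j\delta_j-O(\eta D)$. The sets $E_j(\sigma)$ increase with $j$, and hence (\ref{3.3}) gives
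\begin{equation}\label{7.1}
\mes E_0(\sigma)\le q^{O(\eta K)}\Bigl(\lambda_0^{-2}\prod_{j<D}2\kappa_j\Bigr)^{K_d}\mes\{F_\sigma\ne0\}.
\end{equation}

At a point of the set in the theorem, (\ref{3.2}) provides a type for which $|F_\Z^*|\ge U/T$. Then $\lambda_0\ge U/T$. Also $\Z$ is occupied, so at least $\prod\kappa_j$ of the $F_\sigma$ are non-zero, and thus $\prod\kappa_j\le n$. By (\ref{3.1}), the bracket in (\ref{7.1}) is at most $q^\eta n/U^2$ for this type. Finally, $F^*_\Z$ is the sum of those $F_\sigma$ for which the point lies in $E_0(\sigma)$, so the point lies in at least $U/T$ of these sets. We sum (\ref{7.1}) over $\sigma$, divide by $U/T$, and sum over the types that arise. Since $T^2\le q^\eta$, this proves the theorem.
\end{proof}

\begin{lemma}\label{lem72}
Let $(F_\sigma)$ be any admissible family of degree $d$, and put $G=\sum_\sigma|F_\sigma|^2$. When $2\le\rho\le2K_d$ and $Y\ge1$, one has
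\[
\int|F|^\rho\le Y^{\rho/2}\int G^{\rho/2}+q^{(\rho-1)/2+O(\eta K)}Y^{(\rho-1)/2-K_d}\sum_\sigma\int|F_\sigma|^\rho.
\]
\end{lemma}

\begin{proof}
We need only consider points at which $|F|^2>YG$. At such a point every $|F_\sigma|$ is less than $|F|$, and the terms with $|F_\sigma|\le|F|/(2q)$ contribute at most $|F|/2$. The remaining terms fall into at most $Q=\log_2q+3$ ranges $\lambda/2<|F_\sigma|\le\lambda$ with $\lambda\in2^\Z$. Choose $\lambda$ so that the terms in its range have a sum of modulus at least $|F|/(2Q)$. Define powers of two $U$ and $n$ by requiring that $U\le|F|/(2Q\lambda)<2U$, and that the number of these terms lies in $(n/2,n]$. Since $G\ge n\lambda^2/8$, we have
\[
1\le n\le2q,\quad U\le q\quad\text{and}\quad U^2/n\ge Y/(128Q^2).
\]
In particular, only $O(Q^2)$ pairs $(U,n)$ occur.

Apply Theorem \ref{thm7} to the functions $F_\sigma/\lambda$, truncated to this range. The points associated with $(\lambda,U,n)$ contribute to $\int|F|^\rho$ at most
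\[
q^{O(\eta K)}(4Q\lambda)^\rho n^{(\rho-1)/2}(U^2/n)^{(\rho-1)/2-K_d}\sum_\sigma\mes\{\lambda/2<|F_\sigma|\le\lambda\}.
\]
The exponent of $U^2/n$ is negative, and $Q^{O(K)}\le q^{O(\eta K)}$ by (\ref{2.2}). The lemma follows on summing over $\lambda$, $U$ and $n$.
\end{proof}

\section{Strongly diagonal behaviour}
We turn to Theorem \ref{thm1}. By H\"older's inequality, $J_{s,k}(X)^{1/s}$ is non-decreasing in $s$. Since $\lceil2K/3\rceil\le7K/9$, we may therefore suppose, after adjusting $C$, that
\[
2K/3\le s\le K-1\quad\text{and}\quad\eps=1-s/K.
\]
Note that then $4\le s\le2K_{k-1}$. We take $\eta=c\eps$, with $c$ a small absolute constant, and prove by induction on $L$ that
\begin{equation}\label{8.1}
J_{s,k}(p^L)\le(\Theta p^L)^s,\quad\text{where $\Theta=2q$}.
\end{equation}
This is trivial for $L\le D$. Let $L>D$, and assume (\ref{8.1}) for all smaller exponents.

When $\tau$ is a class of level $j\le l$, write
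\[
f_\tau^{(l)}(\bfalp)=\sum_{\substack{0\le x<p^l\\x\in\tau}}e(\alpha_1x+\ldots+\alpha_kx^k),\qquad G_j^{(l)}=\sum_{\text{$\tau$ of level $j$}}|f_\tau^{(l)}|^2.
\]
Norms are taken over $(\mathbb R/\Z)^k$. A substitution $x=\xi+p^jy$ acts on the non-constant coefficients of the phase by a surjective endomorphism of this torus, and so preserves measure. In particular, $\|f_\tau^{(l)}\|_{2s}^{2s}=J_{s,k}(p^{l-j})$. The inductive hypothesis and Minkowski's inequality thus give
\begin{equation}\label{8.2}
\|G_j^{(l)}\|_s\le\Theta p^l\quad(0\le j\le l<L).
\end{equation}

\begin{lemma}\label{lem81}
When $D\le j<l$, one has
\[
\|G_j^{(l)}-G_{j+1}^{(l)}\|_s\le q^{0.63}\|G_{j-D}^{(l-D)}-G_{j-D+1}^{(l-D)}\|_s.
\]
\end{lemma}

\begin{proof}
For $\sigma$ of level $D$, let $H_\sigma$ be the contribution to $G_j^{(l)}-G_{j+1}^{(l)}$ of the classes contained in $\sigma$. By the substitution just described, $\|H_\sigma\|_s$ is the norm on the right hand side.

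Take $d=k-1$, and let $P\in\calP$ act by adding to $\bfalp$ the coefficients of
\[
\widetilde P(x)=k!\,p^{-j}\int_0^xP(y)\,{\rm d}y.
\]
If $h_\sigma(P)\le0$ and $\zeta\in\sigma$, then $P(\zeta+qy)=\sum u_iy^i$ with $u_i\in\Z$, and
\[
\widetilde P(\zeta+p^jv)-\widetilde P(\zeta)=\sum_{i<k}\frac{k!}{i+1}u_ip^{(j-D)i}v^{i+1}\in\Z\quad(v\in\Z).
\]
Thus $H_\sigma$ is invariant under $\calP^\sigma$. The constant polynomial $w/p$ adds $k!\,w/p^{j+1}$ to $\alpha_1$. Since $p>k$, orthogonality shows that $H_\sigma$ has mean zero under these $p$ translations.

Decompose $H_\sigma$ according to the characters of the group of constants $p^{-\mu}\Z/\Z$. This gives $H_\sigma=\sum_{v\bmod p^\mu}H_{\sigma,v}$, where
\[
H_{\sigma,v}(\bfalp+\gamma)=e(v\gamma)H_{\sigma,v}(\bfalp)\quad(\gamma\in p^{-\mu}\Z).
\]
Each component is an average of translates of $H_\sigma$ with unimodular weights. It is therefore invariant under $\calP^\sigma$, and has norm at most $\|H_\sigma\|_s$. The components with $p\mid v$ vanish, by the mean zero property.

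Fix $v$ with $p\nmid v$, and precompose the action with multiplication by an integer inverse to $v$ modulo $p^\mu$. For this new action the family $(H_{\sigma,v})_\sigma$ satisfies (\ref{2.4}), and so is admissible of degree $k-1$. Lemma \ref{lem72}, with $\rho=s$ and $Y=1$, and Minkowski's inequality yield
\[
\Bigl\|\sum_\sigma H_{\sigma,v}\Bigr\|_s\le q^{1/2+1/(2s)+O(\eta)}\max_\sigma\|H_\sigma\|_s.
\]
There are at most $p^\mu\le q^{2\eta}$ values of $v$, and $1/2+1/(2s)\le0.625$. The lemma follows when $\eta$ is small enough.
\end{proof}

Apply Lemma \ref{lem81} a total of $\lfloor j/D\rfloor$ times, and then use (\ref{8.2}). Since $G_L^{(L)}=p^L$, we find by telescoping and (\ref{2.2}) that
\begin{equation}\label{8.3}
\|G_D^{(L)}\|_s\le p^L\Bigl(1+2\Theta\sum_{j\ge D}q^{-0.37\lfloor j/D\rfloor}\Bigr)\le p^L(1+\Theta q^{-0.36}).
\end{equation}

Now take $d=k$, and let $\calP$ act on $(\mathbb R/\Z)^{k+1}$ by addition of coefficients. The functions $e(\alpha_0)f_\sigma^{(L)}(\bfalp)$, with $\sigma$ of level $D$, form an admissible family. Lemma \ref{lem72}, with $\rho=2s$ and $Y=q^{0.35}$, gives
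\[
J_{s,k}(p^L)\le Y^s\|G_D^{(L)}\|_s^s+q^{1/2+O(\eta K)}Y^{s-1/2-K}(\Theta p^L)^s.
\]
Because $K-s=\eps K\ge1$, the total exponent of $q$ in the factor preceding $(\Theta p^L)^s$ is
\[
0.325-0.35(K-s)+O(\eta K)\le-\tfrac1{40}\eps K+O(\eta K)\le-\tfrac1{80}\eps K,
\]
provided that $c$ is small enough. On taking $s$th roots and using (\ref{8.3}), we obtain
\[
p^{-L}J_{s,k}(p^L)^{1/s}\le q^{0.35}+\Theta\bigl(q^{-0.01}+q^{-\eps/80}\bigr)\le q+\tfrac12\Theta=\Theta.
\]
This closes the induction for (\ref{8.1}).

For general $X\ge1$, choose $L$ with $X\le p^L<pX$. Then $J_{s,k}(X)\le(2pqX)^s$. By (\ref{2.1}),
\[
\log\log(2pq)\ll I\log M\ll\eps^{-4}\bigl(\log(2\eps^{-1}\log k)\bigr)^2,
\]
and Theorem \ref{thm1} is proved. Corollary \ref{cor} follows as explained in \S1.

\section{Some consequences of Theorem \ref{thm1}}
We first deduce Theorem \ref{thm3}. Put $s_0=\lfloor K(1-(\log k)^{-1/5})\rfloor$. Corollary \ref{cor} deals with $s\le s_0$. For larger $s$, the trivial bound for the exponential sum gives
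\[
J_{s,k}(X)\le X^{2s-2s_0}J_{s_0,k}(X)\le\exp(k^{2+o(1)})X^{2s-s_0},
\]
and it remains only to observe that $K-s_0\le\Delta$.

Our second application concerns the sums underlying the Vinogradov--Korobov bound for the Hurwitz zeta function.

\begin{theorem}\label{thm9}
There are absolute constants $C_0$ and $\lambda_0$ such that, whenever $2\le N<N'\le2N$, $0<\theta\le1$, and $t=N^\lambda$ with $\lambda\ge\lambda_0$, one has
\[
\Bigl|\sum_{N<n\le N'}(n+\theta)^{-it}\Bigr|\le C_0N^{1-1/(93\lambda^2)}.
\]
\end{theorem}

Ford \cite[Theorem 2]{For} has $133.66$ in place of $93$, with $C_0=9.463$ and $\lambda_0=1$. Heath-Brown \cite{HB} obtains a much stronger exponent from the main conjecture, but at the price of uniformity in $\lambda$.

\begin{proof}
We use Vinogradov's bilinear method. Put $Y=\lfloor N^{1/5}\rfloor$ and $k=\lceil5\lambda/3\rceil$. Shift $n$ by $xy$, average over $1\le x,y\le Y$, and expand $\log(1+xy/(n+\theta))$ to $k$ terms. Since $t(Y^2/N)^{k+1}\le N^{-3/5}$, the sum in question is
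\begin{equation}\label{9.1}
\ll N^{2/5}+NY^{-2}\max_n|U_n|,\quad\text{where}\quad U_n=\sum_{x,y\le Y}e\Bigl(\sum_{j=1}^k\gamma_jx^jy^j\Bigr)
\end{equation}
and $|\gamma_j|=t/(2\pi j(n+\theta)^j)$.

Put $H_j=KY^j$. The Fourier coefficients of $|\sum_{y\le Y}e(\alpha_1y+\ldots+\alpha_ky^k)|^{2K}$ are non-negative, have sum $Y^{2K}$, are at most $J_{K,k}(Y)$, and are supported on $|v_j|\le H_j$. Two applications of H\"older's inequality therefore give
\[
|U_n|^{4K^2}\le Y^{8K^2-4K}J_{K,k}(Y)^2\prod_{j=1}^k\Sigma_j,\quad\text{where}\quad\Sigma_j=\sum_{|w|\le H_j}\Bigl|\sum_{|v|\le H_j}e(\gamma_jvw)\Bigr|.
\]
On summing the geometric progression, and dividing the range of $w$ into intervals of length at most $1/(2|\gamma_j|)$, we see that
\[
\Sigma_j\ll H_j^2\log(2H_j)\min\{1,|\gamma_j|+|\gamma_j|^{-1}H_j^{-2}\}\le e^{O(k)}Y^{2j}N^{1-\vartheta_j},
\]
where $\vartheta_j=\max\{0,\min\{j-\lambda,\lambda-3j/5\}\}$. Here $\sum_j\vartheta_j=\lambda^2/12+O(\lambda)$. Theorem \ref{thm3}, with $s=K$, now shows that
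\[
|U_n|^{4K^2}\le e^{O(k^3)}Y^{8K^2}N^{-(1/12-o(1))\lambda^2}.
\]
Finally, $4K^2=((5/3)^4+o(1))\lambda^4$ and $12(5/3)^4<93$. Hence $U_n\ll Y^2N^{-1/(93\lambda^2)}$ for large $\lambda$, and the theorem follows from (\ref{9.1}).
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. (2) \textbf{184} (2016), 633--682.
\bibitem{DFGGL} Y. Deng, C. Fan, S. Guo, Z. Guo and Y. Luo, \emph{Sharp Strichartz estimates on the one-dimensional torus}, arXiv:2609.18670.
\bibitem{For} K. Ford, \emph{Vinogradov's integral and bounds for the Riemann zeta function}, Proc. London Math. Soc. (3) \textbf{85} (2002), 565--633.
\bibitem{GLY} S. Guo, Z. K. Li and P.-L. Yung, \emph{Improved discrete restriction for the parabola}, Math. Res. Lett. \textbf{30} (2023).
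\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.
\bibitem{GMW} L. Guth, D. Maldague and H. Wang, \emph{Improved decoupling for the parabola}, J. Eur. Math. Soc. \textbf{26} (2024), 875--917.
\bibitem{HB} D. R. Heath-Brown, \emph{A new $k$th derivative estimate for exponential sums via Vinogradov's mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 88--103.
\bibitem{JL} B. Johnsrude and Z. Lin, \emph{Restricted projections and Fourier decoupling in $\mathbb Q_p^n$}, arXiv:2406.19473.
\bibitem{KS} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. \textbf{29} (2019), 1886--1948.
\bibitem{PS} M. Pramanik and A. Seeger, \emph{$L^p$ regularity of averages over curves and bounds for associated maximal operators}, Amer. J. Math. \textbf{129} (2007), 61--103.
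\bibitem{Ste} S. B. Stechkin, \emph{On mean values of the modulus of a trigonometric sum}, Trudy Mat. Inst. Steklov. \textbf{134} (1975), 283--309.
\bibitem{Stei} R. S. Steiner, \emph{Effective Vinogradov's mean value theorem via efficient boxing}, arXiv:1603.02536.
\bibitem{Woo14} T. D. Wooley, \emph{Approximating the main conjecture in Vinogradov's mean value theorem}, arXiv:1401.2932.
\bibitem{Woo16} T. D. Wooley, \emph{The cubic case of the main conjecture in Vinogradov's mean value theorem}, Adv. Math. \textbf{294} (2016), 532--561.
\bibitem{Woo19} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. London Math. Soc. (3) \textbf{118} (2019), 942--1016.
\end{thebibliography}
\end{document}
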